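\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}
\usepackage[hmarginratio={1:1},vmarginratio={1:1},textwidth=430pt]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{algorithm}{Algorithm}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\Op}{O_{\prec}}
\allowdisplaybreaks

\title[The MBO scheme on graphs of bounded degree]{Large data limit of the MBO scheme for data clustering: graphs of bounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the MBO scheme on the $m$-nearest-neighbor graph of $n$ random points on a closed manifold of dimension $k\ge3$ converges almost surely to mean curvature flow, with $m$ large but \emph{independent of $n$}. The flow takes place in a conformal metric determined by the sampling density. Every vanishing step size $h\ge\epsilon^{1+c}$ is admissible, where $\epsilon=n^{-1/k}$ is the order of the edge lengths and $c>0$. This includes the whole regime $\epsilon=o(h)$ that Laux and Lelmi expected for much denser graphs.

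We also prove convergence of the heat operator, the eigenvalues and the eigenvectors of these graphs, and show that $n^{\delta}h^{-k/2}$ eigenvectors suffice to run the scheme, for any $\delta>0$.

\medskip
\noindent\textbf{Keywords:} Graph MBO, clustering, nearest-neighbor graphs, stochastic homogenization, viscosity solutions.

\medskip
\noindent\textbf{Mathematical Subject Classification (MSC2020)}: 35R02 (primary), 35D40, 53E10, 60K37, 62H30.
\end{abstract}

\section{Introduction}

The scheme of Merriman, Bence and Osher \cite{MBO} moves an interface by mean curvature using only the heat equation and a threshold. Its version on graphs \cite{MKB,vG} is a standard method for clustering and semi-supervised learning. Starting from labels in $\{0,1\}$, it repeats two operations:
\begin{enumerate}
\item \textbf{Diffusion}. Apply the heat operator of the graph for a time $h$.
\item \textbf{Thresholding}. Round the result to $0$ or $1$.
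\end{enumerate}

In the continuum, convergence to mean curvature flow goes back to Evans \cite{Ev93} and to Barles and Georgelin \cite{BG}. The large data limit was first studied by Laux and Lelmi \cite{LL1,LL2}. They sample $n$ points from a $k$-dimensional manifold and connect points at distance at most $\epsilon$. In \cite{LL2} they prove convergence of the two-class dynamics to a weighted mean curvature flow, assuming $h\gg(\log n)^{-\alpha}$ and a uniform gap between the eigenvalues of the limiting Laplacian. Their almost sure result requires degrees of order at least $n^{4/(k+4)}$. Guided by the work of Misiats and Yip on the square lattice \cite{MY}, they expect $\epsilon=o(h)$ to be sufficient. For several classes, Kr\"amer \cite{Kr} gives a conditional result for the continuum scheme on the weighted manifold.

The graphs used in computations are far sparser. Each point is joined to a fixed number $m$ of nearest neighbors, typically of the order of ten; see for instance \cite{JME,CCTS}. No law of large numbers then acts on the neighborhood of a vertex. The graph Laplacian of a smooth function is typically of order $1/\epsilon$ and has no limit, and the graph is not even connected. The continuum theory for nearest-neighbor graphs, as in Calder and Garc\'ia Trillos \cite{CG}, needs $m$ to grow at least logarithmically. The closest results with bounded average degree that we know are those of Armstrong and Venkatraman \cite{AV1,AV2} on harmonic functions and spectra, and of Dario and Gu \cite{DG} on heat kernels. They give optimal or nearly optimal rates for linear problems in flat, statistically homogeneous media: Poisson clouds with a fixed connection radius, and Bernoulli percolation. Clustering, however, is driven by the variations of the density.

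In this paper we keep $m$ fixed and allow any smooth positive density $\rho$ on a closed manifold $(M,g)$. Theorem~\ref{thm:main} states that the scheme converges to mean curvature flow in the metric $\rho^{2/k}g$, through singularities, for all step sizes $\epsilon^{1+c}\le h\ll1$. No assumption on the spectrum is made. Theorem~\ref{thm:heat} gives the convergence of the heat operator and of the spectrum, which is also the input needed for spectral clustering. To our knowledge, neither result was known for fixed $m$.

The main difficulty is precision. Curvature changes the diffused labels only by $O(\sqrt h)$, and all errors have to be smaller than this. The proof rests on three observations.

First, the ranking of neighbors does not see local dilations. In suitable coordinates for $\rho^{2/k}g$, the graph near a point is therefore the nearest-neighbor graph of a homogeneous Poisson process, except at a set of defects of density about $h+\epsilon$.

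Second, the annealed law of the random walk on the Poisson graph is exactly rotation invariant. Thresholding with a radial kernel produces mean curvature motion whatever its profile, as in \cite{IPS}. We thus need a sharp bound only for the \emph{fluctuations} of the heat operator, while any algebraic rate suffices for its mean. Isotropy serves a similar purpose in \cite{SZ}. To bound the fluctuations we measure the effect of resampling one cell, following Yurinskii \cite{Yu} and Gloria and Otto \cite{GO}. We combine this with a gradient estimate obtained by induction on scales, in the spirit of \cite{AL,AS,AD}. We give complete proofs of these estimates and use no result from homogenization theory.

Third, the remaining noise shifts the interface by about $\epsilon$, which would impose $h\gg\epsilon$ with some room to spare. This shift does not accumulate. We remove it by diffusing the test functions on the graph for a short time, a variant of the perturbed test function method of Evans \cite{Ev89}.

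\medskip
Section~\ref{sec:scheme} defines the graph and the scheme, and Section~\ref{sec:main} states the main results. Section~\ref{sec:level} recalls the level set equation. Section~\ref{sec:poisson} states our estimates for Poisson graphs. The proofs are in Section~\ref{sec:proofs}, and the Appendix contains the geometric and probabilistic tools.

\medskip
\textbf{Notation}. A quantity is \emph{negligible} if it is $O(n^{-p})$ for every $p$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. We write $X\prec Y$ or $X=\Op(Y)$ if, for all $\alpha,p>0$, we have $|X|\le n^\alpha Y+n^{-p}$ w.o.p. Such bounds are uniform in the deterministic parameters, so polynomially many of them can be used at once. We set $\ell:=(\log n)^2$.

\section{The MBO scheme on nearest-neighbor graphs}\label{sec:scheme}

Let $M\subset\R^d$ be a smooth closed connected submanifold of dimension $k\ge3$, with induced metric $g$. Let $x_1,x_2,\dots$ be independent points with a smooth positive density $\rho$. In the graph $G_n$ on $\{x_1,\dots,x_n\}$, two points are joined if one is among the $m$ points closest to the other in $\R^d$. All edges have weight one.

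Let $V_n$ be the largest component of $G_n$. The other components will turn out to have at most $\ell^{k+1}$ vertices each. No label can enter them, and we discard them. Put $\epsilon=\epsilon_n:=n^{-1/k}$. The random walk Laplacian
\[
\Delta_nu(x):=\frac1{\epsilon^2\deg(x)}\sum_{y\sim x}\big(u(x)-u(y)\big),\qquad x\in V_n,
\]
is self-adjoint in $L^2(\pi_n)$, where $\pi_n$ is the probability measure on $V_n$ proportional to the degree. Let $0=\lambda_n^1<\lambda_n^2\le\cdots$ be its eigenvalues and $v_n^j$ orthonormal eigenvectors.

\begin{algorithm}[MBO scheme]\label{alg1}
Given $h_n>0$ and $\chi_n^0:V_n\to\{0,1\}$, let $\chi_n^{l+1}$ be the indicator function of $\{e^{-h_n\Delta_n}\chi_n^l\ge\frac12\}$.
\end{algorithm}

\begin{algorithm}[Approximate MBO scheme]\label{alg2}
Proceed as in Algorithm~\ref{alg1}, with $e^{-h_n\Delta_n}\chi$ replaced by $\sum_{j\le K_n}e^{-h_n\lambda_n^j}\pi_n(v_n^j\chi)\,v_n^j$.
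\end{algorithm}

\section{Main results}\label{sec:main}

From now on, distances, gradients and norms on $M$ refer to the metric
\[
\tilde g:=\rho^{2/k}g ,
\]
whose volume measure is the sampling distribution. Let $\Delta=-\operatorname{div}\nabla$ be its Laplacian, with eigenvalues $\lambda_1<\lambda_2\le\cdots$, and put $\cF\psi:=|\nabla\psi|\operatorname{div}(\nabla\psi/|\nabla\psi|)$. Given $\sigma>0$ and $u_0\in C(M)$, let $u$ be the viscosity solution of
\begin{equation}\label{eq:level}
\partial_tu=\sigma\cF u,\qquad u(0,\cdot)=u_0.
\end{equation}
We call initial labels $\chi_n^0$ \emph{compatible} with $u_0$ if, on every compact subset of $\{u_0\neq0\}$, they equal $\one_{\{u_0>0\}}$ for large $n$.

\begin{theorem}\label{thm:main}
For each $k\ge3$ there are $m_0=m_0(k)$ and $c=c(k)>0$, and for each $m\ge m_0$ there is $\sigma=\sigma(k,m)>0$, with the following property. Let
\[
h_n\to0,\qquad h_n\ge\epsilon_n^{1+c}.
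\]
Run Algorithm~\ref{alg1}, or Algorithm~\ref{alg2} with $K_n\ge\min\{|V_n|,n^\delta h_n^{-k/2}\}$ for some $\delta>0$. Then, almost surely, for every $u_0\in C(M)$, all compatible initial labels and every compact subset $\mathcal K$ of $\{u\ne0\}\subset[0,\infty)\times M$, we have for large $n$
\[
\chi_n^l(x)=\one_{\{u>0\}}(lh_n,x)\qquad\text{whenever $x\in V_n$ and }(lh_n,x)\in\mathcal K .
\]
\end{theorem}

\begin{remark}
Some comments are in order.
\begin{enumerate}[(i)]
\item In terms of the original metric $g$, the interface has normal velocity
\[
-\sigma\rho^{-2/k}\Big(H+\frac{k-1}{k}\,\partial_\nu\log\rho\Big).
\]
It decreases $\int\rho^{1-1/k}\,dS$, and thus prefers cuts through regions of low density. The constant $\sigma$ is the effective diffusivity of a Poisson graph (Theorem~\ref{thm:clt}).
\item Every $h_n\to0$ with $\epsilon_n=o(h_n)$ is admissible. So is $h_n=\epsilon_n^{1+c}$, for which a smooth interface advances by a vanishing fraction of an edge length in each step.
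\item We do not treat $k=2$ or more than two classes, and we do not optimize $c$ or $m_0$. The size of $m$ is used only in Lemma~\ref{lem:regular}. Since our graphs differ from the fixed-radius graphs of \cite{LL2}, Theorem~\ref{thm:main} does not formally contain the results of that paper.
\end{enumerate}
\end{remark}

The same constant $\sigma$ governs the linear theory.

\begin{theorem}\label{thm:heat}
Let $k\ge3$ and $m\ge m_0$. Almost surely the following hold.
\begin{enumerate}[(i)]
\item For every $t_0>0$, all large $n$ and all $f\in C^4(M)$,
\[
\sup_{t\le t_0}\max_{V_n}\big|e^{-t\Delta_n}f-e^{-\sigma t\Delta}f\big|\le C(t_0)\,n^{-1/(10k)}\|f\|_{C^4}.
\]
\item For every $j$ we have $\lambda_n^j\to\sigma\lambda_j$. Every subsequence has a further subsequence along which $\max_{V_n}|v_n^j-f_j|\to0$, for a normalized eigenfunction $f_j$ of $\Delta$ with eigenvalue $\lambda_j$.
\end{enumerate}
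\end{theorem}

Part (i) is much too weak to imply Theorem~\ref{thm:main} for small steps. For those we need a consistency estimate for the \emph{corrected} test functions
\begin{equation}\label{eq:hat}
\hat\psi:=e^{-\epsilon^2s\Delta_n}\psi,\qquad s:=\epsilon^{-20c}.
\end{equation}
Lemmas~\ref{lem:basic} and \ref{lem:chart} below give $\max_{V_n}|\hat\psi-\psi|\prec\epsilon\sqrt s\,\|\psi\|_{C^1}$, and the right-hand side tends to zero as a power of $n$.

\begin{theorem}\label{thm:cons}
Let $h=h_n$ be as in Theorem~\ref{thm:main}. Almost surely, for every $\Lambda\ge1$,
\begin{equation}\label{eq:cons}
e^{-h\Delta_n}\one_{\{\hat\psi\ge0\}}(x)\le\frac12+\frac{\hat\psi(x)+\sigma h\cF\psi(x)}{\sqrt{4\pi\sigma h}\,|\nabla\psi(x)|}+o(\sqrt h),
\end{equation}
uniformly over $x\in V_n$ and $\psi$ with $\|\psi\|_{C^4}\le\Lambda$, $|\nabla\psi(x)|\ge1/\Lambda$ and $|\hat\psi(x)|\le\Lambda h$.
\end{theorem}

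\section{The level set equation for MCF on a manifold}\label{sec:level}

We use the following standard facts; see \cite{Il}, \cite{BG} and \cite[Section~4]{LL2}. Problem \eqref{eq:level} has a unique continuous viscosity solution $u$, and $\Psi\circ u$ is again a solution for every continuous $\Psi$. An upper semicontinuous function $w$ is a subsolution if and only if, at every local maximum of $w-\varphi$ with $\varphi$ smooth and $t>0$,
\begin{equation}\label{eq:sub}
\partial_t\varphi\le\sigma\cF\varphi\ \text{ if }\nabla\varphi\ne0,\qquad \partial_t\varphi\le0\ \text{ if }\nabla\varphi=0\text{ and }\nabla^2\varphi=0 .
\end{equation}
Finally, if a bounded subsolution is upper semicontinuous on $[0,\infty)\times M$ and lies below a continuous solution at $t=0$, then it does so at all times.

\section{Random walks on Poisson graphs}\label{sec:poisson}

Let $\Pi$ be a Poisson process of intensity one on the torus $\T=\R^k/n\Z^k$. Fix $\delta_1>0$ and let $0\le\vartheta\le n^{-\delta_1}$. A \emph{gauge} is a deterministic measurable function $\sd$ with
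\[
\big|\sd(y,y')-|y-y'|\big|\le\vartheta|y-y'| .
\]
The graph $G^\sd$ joins each $y\in\Pi$ to the $m$ other points with smallest $\sd(y,\cdot)$, ties being broken by Euclidean distance. For $\vartheta=0$ we speak of the \emph{flat graph}.

A graph with vertices in $\T$ is \emph{regular} if it satisfies:
\begin{enumerate}[(R1)]
\item Edges have length at most $\ell$, and balls of radius $\ell$ contain at most $\ell^{k+1}$ vertices.
\item Exactly one component $\cC$ has diameter greater than $\ell$. It meets every ball of radius $\ell$, and any $y,y'\in\cC$ with $|y-y'|\le20\ell$ are joined by a path in $B(y,C\ell)$, where $C=C(k)$.
\end{enumerate}

\begin{lemma}\label{lem:regular}
If $m\ge m_0(k)$, then $G^\sd$ is regular w.o.p.
\end{lemma}

On a regular graph we write $\langle u,v\rangle=\sum_{y\in\cC}\deg(y)u(y)v(y)$, with associated norms $\|\cdot\|_p$. We let $\cE$ be the Dirichlet form, so that $\cE(u)=\cE(u,u)$ is the sum over the edges of the squared increments. Let $P_t$ be the semigroup of the simple random walk $X_t$ on $\cC$ with jump rate one, and let $q_t$ be its kernel with respect to $\langle\cdot,\cdot\rangle$. For $z\in\Z^k/n\Z^k$ we define
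\[
|\nabla u|(z):=\operatorname{osc}\big(u;\cC\cap B(z,10\ell)\big),\qquad
\Gamma(t):=\max_z\max_{\|f\|_\infty\le1}|\nabla P_tf|(z).
\]
The function $\Gamma$ is non-increasing and at most $2$. For a cube $Q$ let $A_Qu:=\langle\one_Q,u\rangle/\langle\one_Q,1\rangle$. The orthogonal projection $A_r$ replaces $u$ by $A_Qu$ on each cube $Q$ of a fixed grid of mesh $r$. We tacitly round meshes so that the grids tile $\T$.

\begin{lemma}\label{lem:basic}
On a regular graph the following hold for all $t\le n$, with deterministic losses that are powers of $\ell$.
\begin{enumerate}[(a)]
\item The walk from $y$ leaves $B(y,\ell^3\sqrt{1+t})$ before time $t$ with negligible probability.
\item $q_t\prec(1+t)^{-k/2}$ and $\|\partial_tP_t\|_{\infty\to\infty}\prec(1+t)^{-1}$.
\item $\sum_z|\nabla u|(z)^2\prec\cE(u)$ for every $u$.
\item $\|P_t(I-A_r)\|_{\infty\to\infty}\prec r/\sqrt t$ for $\ell^2\le r\le\sqrt t$.
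\end{enumerate}
\end{lemma}

To connect this model with $G_n$, we replace the sample by a Poisson process on $M$ with $n$ points on average. It has exactly $n$ points with probability of order $n^{-1/2}$. Hence whatever holds w.o.p.\ for the Poisson sample holds for the original sample for all large $n$, almost surely, by the Borel--Cantelli lemma.

Around each $p\in M$ we choose coordinates $\xi$ in which $\tilde g=I+O(|\xi|^2)$ and $\det\tilde g=1$. In the \emph{microscopic} coordinates $y=\xi/\epsilon$, the sample is Poisson with intensity one.

\begin{lemma}\label{lem:chart}
Fix $\delta>0$ and let $1\le T\le\epsilon^{-2}n^{-\delta}$. For each $p\in M$ there is a gauge with $\vartheta\prec\epsilon^2T+\epsilon$ such that, w.o.p., $G_n$ coincides with $G^\sd$ and $V_n$ coincides with $\cC$ in the microscopic ball $B(0,\ell^5\sqrt T)$.
\end{lemma}

By Lemma~\ref{lem:basic}(a), we may then replace $e^{-\epsilon^2t\Delta_n}$ by $P_t$ in the ball of half this radius, for $t\le T$. We always take $p$ in a deterministic $\epsilon$-net of $M$.

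Next consider the $m$-nearest-neighbor graph of a Poisson process of intensity one in $\R^k$, with a point added at $0$. Bias its law by $\deg(0)\one\{0\text{ is in an infinite component}\}$, and let $\bar d$ be the mean of this weight. Let $Y_t$ be the position at time $t$ of the walk started at $0$. Its annealed law is rotation invariant and does not depend on $n$. We check in the Appendix that $\bar d>0$ and that, for the flat graph, $t\le n$ and bounded $f$,
\begin{equation}\label{eq:campbell}
\E\sum_{y\in\cC}\deg(y)\,E_yf(y,X_t)=\bar d\int_\T\E f(y,y+Y_t)\,dy
\end{equation}
up to a negligible error. In particular, Lemma~\ref{lem:basic} gives
\begin{equation}\label{eq:Ytails}
|Y_t|\prec\sqrt{1+t},\qquad\PP(|Y_t|\le\varrho)\prec\varrho^kt^{-k/2}\quad\text{for }\varrho\ge1 .
\end{equation}

\begin{theorem}\label{thm:clt}
There are $\sigma=\sigma(k,m)>0$ and $\beta=\beta(k)\in(0,\frac14)$ such that, with $Z$ a centered Gaussian vector of covariance $2\sigma I$, as $t\to\infty$:
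\begin{enumerate}[(i)]
\item $V(t):=\frac1{2k}\E\min\{|Y_t|^2,t^2\}=\sigma t+O(t^{12/13})$.
\item $|\E f(Y_t/\sqrt t)-\E f(Z)|\le Ct^{-\beta}(\sup|f|+\operatorname{Lip}f)$ for all $f$.
\item $\E\big[|Y_t|^j;1\le|Y_t|\le t\big]=t^{j/2}\big(\E|Z|^j+O(t^{-\beta})\big)$ for $j=\pm1$.
\end{enumerate}
\end{theorem}

Below, $U_Q$ denotes a uniform point of $Q$, independent of $Y_t$.

\begin{theorem}\label{thm:quenched}
For the graph $G^\sd$ the following hold.
\begin{enumerate}[(i)]
\item $\Gamma(t)\prec(1+t)^{-1/2}$, simultaneously for all $t\le n$.
\item If $t\le n$, $f:\T\to[-1,1]$ is deterministic and $Q$ is a cube of side $r\in[\ell^2,\sqrt t]$, then
\[
\big|A_QP_tf-\E f(U_Q+Y_t)\big|\prec(rt)^{-1/2}+\vartheta .
\]
\end{enumerate}
\end{theorem}

We fix the exponent in Theorem~\ref{thm:main} by
\begin{equation}\label{eq:c}
20c:=\min\{\beta/2,\,1/(8k)\}.
\end{equation}

\section{Proofs}\label{sec:proofs}

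\subsection{Convergence of the dynamics: Proof of Theorem~\ref{thm:main}}

We deduce the theorem from Theorem~\ref{thm:cons} by the method of relaxed limits \cite{BG}.

\emph{Step 1. Truncation.} Let $\lambda=n^{\delta/k}/h$ and $t=1/(\epsilon^2\lambda)$. By Lemmas~\ref{lem:basic}(b) and \ref{lem:chart},
\[
\#\{j:\lambda_n^j\le\lambda\}\le e\operatorname{t{}r}\big(e^{-\Delta_n/\lambda}\big)\prec nt^{-k/2}=n^{\delta/2}h^{-k/2}.
\]
So Algorithm~\ref{alg2} discards only eigenvalues larger than $\lambda$. As $\pi_n(x)\ge1/(2mn)$, its diffusion step differs from the exact one by at most $\sqrt{2mn}\exp(-n^{\delta/k})$, which is negligible.

\emph{Step 2. One iteration.} Fix a label $b\in\{0,1\}$ and $\Lambda\ge1$. Suppose that $\|\psi\|_{C^4}\le\Lambda$ and that $\hat\psi\ge0$ at all vertices with label $b$ at step $l$. We claim that if $x$ has label $b$ at step $l+1$ and $|\nabla\psi(x)|\ge1/\Lambda$, then
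\begin{equation}\label{eq:step}
\hat\psi(x)+\sigma h\cF\psi(x)\ge-\omega_nh,
\end{equation}
where $\omega_n\to0$ depends on $\Lambda$ but not on $\psi$, $x$ or $l$. Otherwise we add a positive constant to $\psi$ so that equality holds. If $\omega_n\to0$ slowly enough, Theorem~\ref{thm:cons} then gives $e^{-h\Delta_n}\one_{\{\chi_n^l=b\}}(x)\le\frac12-h$. By Step~1, neither algorithm assigns the label $b$ to $x$.

One consequence is the following. If a ball of fixed radius around $x$ contains no label $b$ and $n$ is large, then $x$ does not receive the label $b$. To see this, take $\psi\ge1$ outside the ball, with $\psi(x)=-1$ and $|\nabla\psi(x)|=1$.

\emph{Step 3. Balls.} We claim that there is $C_1$ such that, for each small $\varrho$ and $n$ large depending on $\varrho$: if $B_\varrho(x_0)$ contains no label $b$ at step $l_0$, then $B_{\varrho/3}(x_0)$ contains none at the steps $l$ with $0\le(l-l_0)h\le\varrho^2/C_1$.

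Let $\phi$ be smooth, equal to $\operatorname{dist}(\cdot,x_0)^2$ in a ball of fixed radius, and bounded away from zero outside it. Then $\cF\phi\le C$ wherever $\nabla\phi\neq0$. Suppose that all vertices with label $b$ satisfy $\hat\phi\ge\theta$, where $\theta\in[\varrho^2/4,\varrho^2/2]$. This holds at step $l_0$ with $\theta=\varrho^2/2$. Let $x$ receive the label $b$ at the next step, with $\hat\phi(x)<\theta$. By the last observation of Step~2 we have $\phi(x)\ge\theta/2$, so $|\nabla\phi(x)|$ is bounded below. Now \eqref{eq:step} for $\phi-\theta$ gives $\hat\phi(x)\ge\theta-(\sigma C+1)h$. The claim follows by induction.

\emph{Step 4. The subsolution property.} Let $\mathcal Z^b\subset[0,\infty)\times M$ be the closed set of subsequential limits of points $(l_nh_n,x_n)$ with $\chi_n^{l_n}(x_n)=b$. We verify \eqref{eq:sub} for $\one_{\mathcal Z^b}$. Only points $(t_0,x_0)\in\mathcal Z^b$ need to be considered, and there the restriction of $\varphi$ to $\mathcal Z^b$ has a local minimum.

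Suppose that $\nabla\varphi(t_0,x_0)\ne0$. Without changing the derivatives of order at most two at this point, we can make the minimum strict and global on a strip $[t_0-\tau,t_0+\tau]\times M$. Let $(t_n,x_n)$ minimize $\hat\varphi$ among the points of the strip with label $b$. Along a subsequence, $(t_n,x_n)\to(t_0,x_0)$. Apply \eqref{eq:step} to $\psi=\varphi(t_n-h,\cdot)-\hat\varphi(t_n,x_n)$. By linearity of \eqref{eq:hat},
\[
\hat\psi(x_n)=-h\big(\partial_t\varphi(t_0,x_0)+o(1)\big).
\]
Hence $\partial_t\varphi\le\sigma\cF\varphi$ at $(t_0,x_0)$.

Suppose instead that $\nabla\varphi=0$, $\nabla^2\varphi=0$ and $\partial_t\varphi>0$ at $(t_0,x_0)$. For small $\tau$ and $\varrho^2=2C_1\tau$, we have $\varphi(t_0-\tau,\cdot)<\varphi(t_0,x_0)$ on $\overline{B_\varrho(x_0)}$. So $\mathcal Z^b$ misses this ball at time $t_0-\tau$. Step~3 gives $(t_0,x_0)\notin\mathcal Z^b$, a contradiction.

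\emph{Step 5. Conclusion.} By compatibility and Step~3, the time-zero slice of $\mathcal Z^1$ lies in $\{u_0\ge0\}$. Comparison gives $\one_{\mathcal Z^1}\le\Psi(u)$ for every continuous $\Psi\ge\one_{[0,\infty)}$. Thus $\mathcal Z^1\subset\{u\ge0\}$, and likewise $\mathcal Z^0\subset\{u\le0\}$. This is the assertion. \qed

\subsection{The heat operator and the spectrum: Proof of Theorem~\ref{thm:heat}}

(i) Let $T=\epsilon^{-3/2}$ and $\tau=\epsilon^2T=\epsilon^{1/2}$. Use Lemma~\ref{lem:chart} at a net point $p$ within distance $\epsilon$ of $x\in V_n$, so that $\vartheta\prec\tau$. Let $f$ be a monomial of degree one or two in $y/\sqrt T$, cut off outside $B(0,\ell^4\sqrt T)$. Both parts of Theorem~\ref{thm:quenched}, with $r=\ell^2$, give
\[
|P_Tf(x)-\E f(Y_T)|\prec T^{-1/2}+\vartheta\prec\tau .
\]
Now expand an arbitrary $f\in C^3(M)$ to second order at $p$. By isotropy and Theorem~\ref{thm:clt}(i),
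\[
\big|e^{-\tau\Delta_n}f(x)-f(x)+\sigma\tau\Delta f(x)\big|\prec\big(\tau^{3/2}+\tau T^{-1/13}\big)\|f\|_{C^3}.
\]
The event on which this holds does not depend on $f$. Since $T^{-1/13}=\epsilon^{3/26}$, we obtain w.o.p.
\[
\max_{V_n}|e^{-\tau\Delta_n}f-e^{-\sigma\tau\Delta}f|\le\tau\epsilon^{1/10}\|f\|_{C^4}.
\]
The graph semigroup contracts the maximum norm, and $e^{-\sigma t\Delta}$ is bounded on $C^4(M)$. Telescoping proves (i) for multiples of $\tau$. A remaining time less than $\tau$ costs $\Op(\sqrt\tau)\|f\|_{C^1}$, by Lemma~\ref{lem:basic}(a).

(ii) For smooth $f$, part (i) gives
\[
\pi_n(f)=\pi_n(e^{-t\Delta_n}f)=\pi_n(e^{-\sigma t\Delta}f)+o(1).
\]
Letting $n\to\infty$ and then $t\to\infty$, we see that $\pi_n$ converges weakly to the volume measure of $\tilde g$. The min-max principle for $e^{-\Delta_n}$, tested on the span of the first $j$ eigenfunctions of $\Delta$, now yields $\limsup\lambda_n^j\le\sigma\lambda_j$.

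Conversely, let $v$ be an eigenvector with bounded eigenvalue $\lambda$ and $\max|v|=1$. Put $\delta=1/(100k)$ and $\tau=n^{-\delta}$. From $v=e^{\lambda\tau}e^{-\tau\Delta_n}v$ and Theorem~\ref{thm:quenched}(i) we get
\[
|v(x)-v(x')|\le n^\delta(\operatorname{dist}(x,x')+\epsilon).
\]
A partition of unity at scale $n^{-2\delta}$ produces $f$ with $|f|\le1$, $\max_{V_n}|f-v|\le Cn^{-\delta}$ and $\|f\|_{C^4}\le Cn^{8\delta}$. By (i),
\[
e^{-\lambda}v=e^{-\Delta_n}v=e^{-\sigma\Delta}f+o(1)\quad\text{uniformly on }V_n.
\]
The functions $e^{-\sigma\Delta}f$ form a precompact set in $C^4(M)$. Along a subsequence, $v$ therefore converges uniformly to a function of supremum norm one. By (i), the limit is an eigenfunction of $\sigma\Delta$ with eigenvalue $\lim\lambda$. Scalar products pass to the limit, so $v_n^1,\dots,v_n^j$ subconverge to orthonormal eigenfunctions. This gives $\liminf\lambda_n^j\ge\sigma\lambda_j$ and completes the proof. \qed

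\subsection{Consistency: Proof of Theorem~\ref{thm:cons}}

\emph{Step 1. Large steps.} Suppose that $h\ge n^{-1/(100k)}$. Then $|\hat\psi-\psi|\le h^2$ for large $n$. Choose a function $f$ of $\psi/h^2$ with
\[
\one_{\{\psi\ge-h^2\}}\le f\le\one_{\{\psi\ge-2h^2\}},\qquad\|f\|_{C^4}\le Ch^{-8}.
\]
By Theorem~\ref{thm:heat}(i), the left-hand side of \eqref{eq:cons} is at most $e^{-\sigma h\Delta}\one_{\{\psi\ge-2h^2\}}(x)+O(h^2)$.

Let $\mathsf s$ be the signed distance to the boundary of this set near $x$, positive inside. Let $W$ be the diffusion generated by $-\Delta$ and started at $x$. Since $|\nabla\mathsf s|=1$, It\^o's formula gives
\[
\mathsf s(W_t)=\mathsf s(x)+\sqrt2B_t-t\Delta\mathsf s(x)+O(t^{5/4})
\]
outside an event of probability $O(t)$, where $B$ is a standard real Brownian motion. At $x$ we have $\mathsf s=\psi/|\nabla\psi|+O(h^2)$ and $-\Delta\mathsf s=\cF\psi/|\nabla\psi|+O(h)$. Taking $t=\sigma h$ proves \eqref{eq:cons}.

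\emph{Step 2. Reductions for small steps.} From now on $\epsilon^{1+c}\le h\le n^{-1/(100k)}$. Put $T=h/\epsilon^2$ and $L=\sqrt T$, and note that $T\ge\epsilon^{-1/2}$. By \eqref{eq:c},
\begin{equation}\label{eq:s}
s\le T^\beta,\qquad s\le\epsilon^{-1/(8k)}.
\end{equation}
We use Lemma~\ref{lem:chart} at a net point $p$ within distance $\epsilon$ of $x$, so that $\vartheta\prec h+\epsilon$. It suffices to prove \eqref{eq:cons} with an error $\Op(\mathrm{Err})$, where
\[
\mathrm{Err}:=L^{-1}s^{-1/10}+T^{-\beta}\sqrt h+h+\epsilon .
\]
Indeed, $L^{-1}s^{-1/10}=\epsilon^{1+2c}/\sqrt h\le\epsilon^c\sqrt h$, so each term is smaller than $\sqrt h$ by a power of $n$.

Replace $\psi$ by its second order Taylor polynomial in the coordinates $\xi$, with coefficients rounded to multiples of $1/n$, plus $\ell^{16}h^{3/2}$. This increases $\psi$ on $B(0,\ell^5L)$, and hence increases the left-hand side of \eqref{eq:cons} up to a negligible error. It changes the right-hand side by $\Op(h)$. So we may assume that $\psi$ is a quadratic polynomial from a deterministic family of polynomial size. This also takes care of the uniformity in $\psi$. Set $E=\{\psi\ge0\}$ and
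\[
\mathfrak l(y):=\frac12+\frac{\psi(y)+\sigma h\cF\psi(p)}{\sqrt{4\pi\sigma h}\,|\nabla\psi(p)|}.
\]
The main term in \eqref{eq:cons} is $P_s\mathfrak l(x)+O(\epsilon)$.

\emph{Step 3. The annealed expansion.} Let $Y=Y_{T-s}$ and $B'=B(0,\ell^4\sqrt s)$. We claim that
\begin{equation}\label{eq:annealed}
\PP(y+Y\in E)=\mathfrak l(y)+\Op(\mathrm{Err})\qquad\text{for }y\in B'.
\end{equation}
Write
\[
\psi(y+Y)=\epsilon N\Big(\lambda+\nu\cdot Y+\frac\epsilon2\mathsf B(Y,Y)\Big),
\]
where $\nu$ is a unit vector, $N$ is the length of the $\xi$-gradient of $\psi$ at $y$, and $\mathsf B$ is a bounded quadratic form. Since $|\hat\psi(x)|\prec h$, we have $|\lambda|\prec\epsilon T+\sqrt s$. Let $\mathsf b$ be the trace of $\mathsf B$ on $\nu^\perp$. Up to $\Op(\epsilon\sqrt s)$, we have $N=|\nabla\psi(p)|$ and $N\mathsf b=\cF\psi(p)$.

By isotropy, $Y=\varrho\omega$, where $\omega$ is uniform on the unit sphere and independent of $\varrho=|Y|$. Let $c_k$ be the density of $\nu\cdot\omega$ at zero. The direction of the projection of $\omega$ onto $\nu^\perp$ is uniform and independent of $\nu\cdot\omega$. Consequently
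\[
\PP(y+Y\in E\mid\varrho)=\frac12+c_k\Big(\frac\lambda\varrho+\frac{\epsilon\varrho\,\mathsf b}{2(k-1)}\Big)+O\Big(\frac{\lambda^2}{\varrho^2}+\epsilon^2\varrho^2\Big).
\]
By \eqref{eq:Ytails}, $\PP(\varrho<1)\prec T^{-k/2}$ and $\E[\varrho^{-2};\varrho\ge1]\prec1/T$. We average using Theorem~\ref{thm:clt}(iii) and the Gaussian identities
\[
c_k\E|Z|^{-1}=(4\pi\sigma)^{-1/2},\qquad\E|Z|=2\sigma(k-1)\E|Z|^{-1}.
\]
The result is $\mathfrak l(y)$, with error $\Op\big(T^{-\beta}(\sqrt h+\sqrt s/L)+h+s/T\big)$. By \eqref{eq:s}, this proves \eqref{eq:annealed}.

\emph{Step 4. The uncorrected set.} We claim that
\begin{equation}\label{eq:uncorrected}
P_T\one_E(x)=P_s\mathfrak l(x)+\Op(\mathrm{Err}).
\end{equation}
Let $w=P_{T-s}\one_E-\mathfrak l$, so that the claim reads $P_sw(x)\prec\mathrm{Err}$. Only the values of $w$ in $B'$ matter. Put $r=s^{1/5}$ and let $Q\subset B'$ be a grid cube of side $r$.

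On $Q$, the function $\mathfrak l-\E\mathfrak l(U_Q)$ is $O(r/L)$ and has Lebesgue mean zero. By Lemma~\ref{lem:local},
\[
|A_Q\mathfrak l-\E\mathfrak l(U_Q)|\prec\frac rL\big(r^{-k/2}+\vartheta\big).
\]
Together with Theorem~\ref{thm:quenched}(ii) and \eqref{eq:annealed}, this gives $A_Qw\prec\mathrm{Err}$.

Theorem~\ref{thm:quenched}(i) gives $|\nabla w|\prec1/L$, so $(I-A_r)w\prec r/L$. As $I-A_r$ is a projection, Lemma~\ref{lem:basic}(d) yields
\[
P_s(I-A_r)w(x)\prec\frac r{\sqrt s}\cdot\frac rL=L^{-1}s^{-1/10}.
\]
Adding the two contributions proves \eqref{eq:uncorrected}.

\emph{Step 5. The corrected set.} It remains to bound $P_T\eta(x)$ from above by $\Op(\mathrm{Err})$, where $\eta:=\one_{\{\hat\psi\ge0\}}-\one_E$. The function $\eta$ is supported within distance $\Op(\sqrt s)$ of $\partial E$, which is a graph of small slope in the chart. Thus $P_T\eta(x)\prec\sqrt s/L$. If $h\ge\epsilon^{1/2}$, this is at most $\epsilon^{1/4}\sqrt h\le\mathrm{Err}$, where we may assume $\beta\le1/8$. So let $h\le\epsilon^{1/2}$.

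Put $R=s^2$. Let $\zeta\ge0$ be one member of a smooth partition of unity at scale $R$. We claim that
\begin{equation}\label{eq:cancel}
\langle\zeta,\eta\rangle\le\Op(R^{k-1}/s).
\end{equation}
By \eqref{eq:s} we have $\vartheta R^k\prec1$. So, by Lemma~\ref{lem:local}(ii), the graph differs from the flat graph at $\Op(1)$ places near the support of $\zeta$. The vertices within distance $2\ell^3\sqrt s$ of these places contribute $\Op(s^{k/2})$, which is admissible.

For $y$ in the flat graph, let $\phi(y)$ be the mean displacement at time $s$ of the walk from $y$, stopped on leaving $B(y,\ell^3\sqrt{1+s})$. Then $|\phi|\prec\sqrt s$. Near the support of $\zeta$, a multiple of $\psi$ equals $\nu\cdot y-b+O(\epsilon R^2)$, with deterministic $b$ and a deterministic unit vector $\nu$. By \eqref{eq:s}, $\epsilon R^2$ is smaller than $1/s$ by a power of $n$. At all the remaining vertices, therefore,
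\[
\eta(y)\le\eta^+(y):=\one\{\nu\cdot(y+\phi(y))\ge b-1/s\}-\one\{\nu\cdot y\ge b+1/s\}.
\]

The function $\Psi(b')=\int_{\{\nu\cdot y\ge b'\}}\zeta\,dy$ satisfies $|\Psi'|\le CR^{k-1}$ and $|\Psi''|\le CR^{k-2}$. Under the degree-biased law of a typical vertex, $\phi$ is symmetric, by reflection invariance. By Campbell's formula, the mean of $\langle\zeta,\eta^+\rangle$ on the flat graph is, up to a negligible error,
\[
\bar d\,\E\big[\Psi(b-1/s-\nu\cdot\phi)-\Psi(b+1/s)\big]\prec R^{k-1}/s+R^{k-2}s=2R^{k-1}/s.
\]
The summands have range of dependence $\Op(\sqrt s)$ and are supported in a layer of width $\Op(\sqrt s)$. Lemma~\ref{lem:local}(i) bounds the fluctuation by
\[
s^{k/2}(R/\sqrt s)^{(k-1)/2}\le R^{k-1}/s,
\]
where we used $k\ge3$. This proves \eqref{eq:cancel}.

Finally, $0\le q_T(x,\cdot)\prec L^{-k}$. Since $q_T=P_{T/2}q_{T/2}$, Theorem~\ref{thm:quenched}(i) shows that its oscillation on the support of $\zeta$ is $\Op(RL^{-k-1})$. Also $\langle\zeta,|\eta|\rangle\prec R^{k-1}\sqrt s$, and only $\Op((L/R)^{k-1})$ members of the partition contribute. Summing over them,
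\[
P_T\eta(x)\le\Op\Big(\frac1{Ls}+\frac{R\sqrt s}{L^2}\Big)=\Op\Big(\frac1{Ls}\Big),
\]
because $s^{7/2}\le L$ by \eqref{eq:s}. \qed

\subsection{Random walks on Poisson graphs: Proofs of Theorems~\ref{thm:clt} and \ref{thm:quenched}}

In the next two lemmas, $t\le n$, $|f|\le1$, and $Q$ is a cube with center $a$ and side $r\in[\ell^2,\sqrt t]$. We put
\[
w(z):=(r+|z-a|)^{1-k}\,\one\{|z-a|\le2\ell^4\sqrt t\}.
\]
Two regular graphs \emph{agree away from} a set $D$ of lattice points if the following holds. A point at distance more than $5\ell$ from $D$ belongs to $\cC^1$ if and only if it belongs to $\cC^2$, and in that case it has the same edges in both graphs.

\begin{lemma}\label{lem:compare}
Let $G^1,G^2$ be regular graphs that agree away from $D$. Suppose that $\Gamma^i(\tau)\le\Lambda_i(1+\tau)^{-1/2}$ for $\tau\le t$, with $\Lambda_i\ge1$. Then $F^i:=A^i_QP^i_tf$ satisfy
\[
|F^1-F^2|\prec\Lambda_2\,t^{-1/2}\sum_{z\in D}J(z).
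\]
The function $J$ depends only on $G^1$, $Q$ and $t$, and
\[
\Big(\sum_zJ(z)^2\Big)^{1/2}\prec r^{1-k/2},\qquad J(z)\prec\Lambda_1w(z).
\]
\end{lemma}

\begin{proof}
Let $v_\tau=P^1_\tau\one_Q/\langle\one_Q,1\rangle_1$ and $u_\tau=P^2_\tau f-F^2$. Extend each of these to $\cC^1\cup\cC^2$ by copying its value at a nearest vertex of its own graph. Write $|v|(z)$ for the maximum of $|v|$ in $B(z,10\ell)$. By Lemma~\ref{lem:basic}(a),(b) and spectral calculus,
\begin{equation}\label{eq:v}
\begin{gathered}
|v_\tau|(z)\prec(r^2+\tau)^{-k/2}\,\one\{|z-a|\le\ell^4(r+\sqrt\tau)\},\\
\cE^1(v_\tau)\prec(1+\tau)^{-1}(r^2+\tau)^{-k/2}.
\end{gathered}
\end{equation}

Consider $\Phi(\tau)=\langle v_\tau,u_{t-\tau}\rangle_1$. The heat equations on the two graphs give, with $v=v_\tau$, $u=u_{t-\tau}$ and $\dot u$ the time derivative of $u$,
\[
\Phi'=\cE^2(v,u)-\cE^1(v,u)+\langle v,\dot u\rangle_2-\langle v,\dot u\rangle_1 .
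\]
All terms away from $D$ cancel. By Lemma~\ref{lem:basic}(b),
\[
|\Phi'(\tau)|\prec\sum_{z\in D}\Big(\frac{\Lambda_2|\nabla v_\tau|(z)}{(1+t-\tau)^{1/2}}+\frac{|v_\tau|(z)}{1+t-\tau}\Big).
\]
We integrate the second summand using \eqref{eq:v}, splitting at $t/2$. For $z$ in the support of $w$, this gives
\[
\Op\big(t^{-1}(r+|z-a|)^{2-k}+t^{-k/2}\big)=\Op\big(t^{-1/2}w(z)\big).
\]
For other $z$ the integral is negligible.

At the final time, $\Phi(t)=F^1-F^2+\Op\big(\sum_{z\in D}|v_t|(z)\big)$, and $|v_t|(z)\prec t^{-1/2}w(z)$. At the initial time, $\langle\one_Q,u_t\rangle_2=0$, so $|u_t|\prec r\Lambda_2t^{-1/2}$ near $Q$. As $\langle\one_Q,1\rangle_1\ge(r/C\ell)^k$, it follows that $\Phi(0)\prec\Lambda_2t^{-1/2}\sum_{z\in D}w(z)$. The first assertion therefore holds with
\[
J(z):=w(z)+\sqrt t\int_0^t\frac{|\nabla v_\tau|(z)}{(1+t-\tau)^{1/2}}\,d\tau .
\]

We have $\sum_zw(z)^2\le Cr^{2-k}$. By Minkowski's inequality, Lemma~\ref{lem:basic}(c) and \eqref{eq:v}, the square-sum norm of the second term of $J$ is
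\[
\prec\sqrt t\int_0^t(1+\tau)^{-1/2}(r^2+\tau)^{-k/4}(1+t-\tau)^{-1/2}\,d\tau\prec r^{1-k/2}.
\]
For the pointwise bound, write $v_\tau=P^1_{\tau/2}v_{\tau/2}$. Then $|\nabla v_\tau|(z)$ obeys the first bound in \eqref{eq:v} with an additional factor $\Lambda_1(1+\tau)^{-1/2}$. Integration gives $J\prec\Lambda_1w$.
\end{proof}

For deterministic $\Lambda\ge1$, say that a random graph satisfies $\mathrm H(\Lambda)$ if $\Gamma(\tau)\prec\Lambda(1+\tau)^{-1/2}$ for all $\tau\le t$. The property $\mathrm H(\sqrt t)$ always holds.

\begin{lemma}\label{lem:conc}
Let $f$ be deterministic.
\begin{enumerate}[(i)]
\item If the flat graph satisfies $\mathrm H(\Lambda)$, then on the flat graph
\[
|A_QP_tf-\E f(U_Q+Y_t)|\prec\Lambda(rt)^{-1/2}.
\]
In particular, the left-hand side is always $\Op(r^{-1/2})$.
\item If the flat graph satisfies $\mathrm H(1)$ and $G^\sd$ satisfies $\mathrm H(\Lambda)$, then on $G^\sd$ the same difference is $\Op\big(\Lambda(rt)^{-1/2}+\Lambda\vartheta\big)$.
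\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $F=A_QP_tf$, set to zero if the graph is not regular. Let $F^{(z)}$ be its value after resampling $\Pi$ in the unit cell at $z$. W.o.p.\ all the resampled graphs are regular and satisfy $\mathrm H(\Lambda)$.

Each of them agrees with the original graph away from $\{z\}$. Indeed, edges change only at vertices within distance $3\ell$ of $z$. A component of diameter at most $\ell$ that contains a point at distance more than $5\ell$ from $z$ is therefore common to both graphs.

Lemma~\ref{lem:compare} gives $\big(\sum_z(F-F^{(z)})^2\big)^{1/2}\prec\Lambda t^{-1/2}r^{1-k/2}$. By the moment inequality \eqref{eq:bblm} with large $p$, and since $k\ge3$,
\[
|F-\E F|\prec\Lambda(rt)^{-1/2}.
\]
Let $N=\langle\one_Q,1\rangle$. By \eqref{eq:campbell}, $\E f(U_Q+Y_t)=\E[NF]/\E N$ up to a negligible error. This weighted mean of $F$ is within the same distance of $\E F$.

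(ii) Apply Lemma~\ref{lem:compare} with $G^1$ flat, $G^2=G^\sd$ and the defect set $D$ of Lemma~\ref{lem:local}(ii). Summing over dyadic annuli gives $\sum_{z\in D}w(z)\prec r^{1-k}+\vartheta\sqrt t$. Now use (i) with $\Lambda=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:clt}]
Since the law of $Y_t$ does not depend on $n$, we may take $n=\lceil t^2\rceil$. Let $\varphi_t(\xi)=\E e^{i\xi\cdot Y_t}$, and assume $|\xi|\le t^{-1/2}$ and $t\le t'\le t^{3/2}$. On the flat graph take $r=t^{1/3}$ and $f(y)=e^{i\xi\cdot y}$ on the fundamental domain centered at $0$. In $B(0,n/4)$, Lemma~\ref{lem:conc}(i) gives
\[
A_rP_tf=\varphi_t(\xi)f+\Op(r^{-1/2}+r|\xi|)=\varphi_t(\xi)f+\Op(t^{-1/6}).
\]
By Lemma~\ref{lem:basic}(d), $P_{t'+t}f=\varphi_t(\xi)P_{t'}f+\Op(t^{-1/6})$ near the origin. Pair this with $\bar f$ on a unit cube and use \eqref{eq:campbell}:
\begin{equation}\label{eq:semigroup}
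\varphi_{t'+t}(\xi)=\varphi_{t'}(\xi)\varphi_t(\xi)+\Op(t^{-1/6}).
\end{equation}
Isotropy and \eqref{eq:Ytails} also give
\begin{equation}\label{eq:taylor}
\varphi_t(\xi)=1-V(t)|\xi|^2+\Op(t^2|\xi|^4).
\end{equation}

Take $|\xi|^2=t^{-13/12}$ and $t'/t$ bounded. Then \eqref{eq:semigroup} and \eqref{eq:taylor} imply
\[
|V(t'+t)-V(t')-V(t)|\prec t^{11/12}.
\]
The case $t'=t$ shows that $\Sigma(t):=\lim_j2^{-j}V(2^jt)$ exists and that $V(t)=\Sigma(t)+O(t^{12/13})$. The general case shows that $\Sigma$ is additive. Being non-negative, it has the form $\Sigma(t)=\sigma t$. The second bound in \eqref{eq:Ytails} gives $V(t)\ge t^{1-\alpha}$ for every $\alpha>0$ and large $t$. Hence $\sigma>0$, and (i) is proved.

Next write $T=jt$ with $j=\lceil T^{1/20}\rceil$. Iterating \eqref{eq:semigroup} gives $\varphi_T=\varphi_t^j+\Op(jt^{-1/6})$. By \eqref{eq:taylor} and (i),
\[
\big|\varphi_T(\xi)-e^{-\sigma T|\xi|^2}\big|\prec jt^{-1/6}+jt^{12/13}|\xi|^2+jt^2|\xi|^4.
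\]
For large $T$, the left-hand side is thus at most $T^{-1/200}$ whenever $|\xi|\sqrt T\le T^{1/200}$.

Given a bounded Lipschitz function, cut it off at radius $T^{\beta'}$ and mollify it at scale $T^{-\beta'}$. By \eqref{eq:Ytails}, this changes both expectations in (ii) by $O(T^{-\beta'})$. The Fourier transform of the new function has $L^1$ norm $O(T^{C(k)\beta'})$. For small $\beta'$, its tail beyond $T^{1/200}$ is negligible. Fourier inversion proves (ii).

For (iii), apply (ii) to $\min\{|z|^{j},t^{\beta''}\}$ with $\beta''$ small, and bound the truncated parts by \eqref{eq:Ytails}. We then decrease $\beta$ so that both (ii) and (iii) hold and $\beta\le1/8$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quenched}]
Part (ii) follows from (i) and Lemma~\ref{lem:conc}. We prove (i) first for the flat graph, using Lemma~\ref{lem:conc}(i). We then repeat the argument for $G^\sd$, using Lemma~\ref{lem:conc}(ii).

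Fix $0<\alpha<\delta_1/2$. It suffices to prove, for all $\tau\le n$,
\begin{equation}\label{eq:induction}
\Gamma(\tau)\prec n^\alpha(1+\tau)^{-1/2}.
\end{equation}
This is trivial for $\tau\le3n^{2\alpha}$. Let $\gamma>0$ be small, depending on $k$ and $\delta_1$. For $n^{2\alpha}\le T\le n/3$, put $t=T^{1-\gamma}$. We show that \eqref{eq:induction} for $\tau\le t$ implies \eqref{eq:induction} at $\tau=3T$. As $\Gamma$ is monotone, only dyadic $T$ are needed. The range of validity then grows by a fixed power in each round, and reaches $n$ after a number of rounds independent of $n$.

By monotonicity and the induction hypothesis, the graph satisfies $\mathrm H(\Lambda)$ up to time $T$, with $\Lambda=\min\{\sqrt T,n^\alpha T^{\gamma/2}\}$. Let $r=T^{1/4}$. For a grid cube $Q$ of side $r$ and center $a$, and a grid cube $B$ of side $\sqrt t$, we have
\begin{equation}\label{eq:boxes}
\big|A_QP_T\one_B-\PP(a+\sqrt TZ\in B)\big|\prec r^{-1/2}+n^\alpha T^{\gamma/2}\vartheta+T^{-\beta/2}.
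\end{equation}
This follows from Lemma~\ref{lem:conc} and Theorem~\ref{thm:clt}(ii), on approximating $\one_B$ from above and below by Lipschitz functions. It holds for all pairs $Q,B$ at once.

Now let $f$ be any function on $\cC$ with $\|f\|_\infty\le1$, possibly depending on the graph. Let $\bar f$ be the step function on $\T$ given by $A_{\sqrt t}f$. By Lemma~\ref{lem:basic}(d),
\[
u:=P_Tf=P_T\bar f+\Op(T^{-\gamma/2}).
\]
For given $Q$, only $\Op(T^{k\gamma/2})$ cubes $B$ contribute to $A_QP_T\bar f$. We sum \eqref{eq:boxes} over these cubes. If $\gamma$ is small enough, we obtain
\[
A_Qu=\E\bar f(a+\sqrt TZ)+\Op(T^{-\gamma/2}).
\]
The expectation is a $CT^{-1/2}$-Lipschitz function of $a$. So $A_ru$ oscillates by $\Op(T^{-\gamma/2})$ on balls of radius $\ell^4\sqrt t$. By Lemma~\ref{lem:basic}(a),(d), the function
\[
P_tu=P_tA_ru+\Op(r/\sqrt t)
\]
oscillates by $\Op(T^{-\gamma/2})$ on balls of radius $2\ell^3\sqrt t$. Up to negligible errors, $|\nabla P_t(P_tu)|(z)$ depends only on the values of $P_tu$ in such a ball, and it does not see additive constants. Therefore
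\[
\Gamma(3T)\le\Gamma(T+2t)\prec\Gamma(t)\,T^{-\gamma/2}\prec n^\alpha T^{-1/2}.\qedhere
\]
\end{proof}

\section{Appendix}

\subsection{Results on nearest-neighbor graphs}

\begin{proof}[Proof of Lemma~\ref{lem:regular}]
We use a block argument; percolation of nearest-neighbor graphs for large $m$ is due to H\"aggstr\"om and Meester \cite{HM}. W.o.p.\ every ball of radius $\ell/4$ contains more than $m+1$ points, and every ball of radius $\ell$ contains at most $\ell^{k+1}$. This gives (R1).

Tile $\T$ by cubes of side $a=(m/K_1)^{1/k}$. Call a cube \emph{typical} if it contains between $a^k/2$ and $2a^k$ points. Choose constants $K_1$ and then $K_2$, depending only on $k$, with these two properties:
\begin{itemize}
\item If all cubes within distance $10\sqrt k\,a$ of a cube are typical, then each point of that cube is joined to all points in the cubes touching it.
\item A ball of radius $K_2a$ covered by typical cubes contains more than $m+1$ points.
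\end{itemize}
Call a cube \emph{good} if all cubes within distance $(10K_2+20\sqrt k)a$ of it are typical, and \emph{bad} otherwise.

Suppose that $y$ chooses $y'$, and that the segment $[y,y']$ meets a good cube. Since $\vartheta\ell\to0$, the ball $B(y,|y-y'|-1)$ contains at most $m+1$ points. If $|y-y'|>3K_2a$, this ball would contain a ball of radius $K_2a$ covered by typical cubes, which is impossible. So $|y-y'|\le3K_2a$. Both endpoints are then connected to the points of the good cube through a short chain of touching cubes.

The range of dependence of goodness, counted in cubes, depends only on $k$. The probability that a cube is bad tends to zero as $m\to\infty$. For $m\ge m_0(k)$, the Peierls argument shows that w.o.p.\ all clusters of touching bad cubes have at most $\ell^{3/4}$ members. The outer boundary of such a cluster is a connected set of good cubes \cite{Ti}. Let $\mathcal G$ consist of the cubes that neither belong to nor are enclosed by a bad cluster. By making detours along outer boundaries, any two cubes of $\mathcal G$ can be joined by a chain of good cubes within distance $O(\ell^{3/4})$ of the segment between them. Moreover, every curve of diameter at least $\ell/2$ meets $\mathcal G$.

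Thus the points in the cubes of $\mathcal G$ lie in one component. Any vertex $y$ of a component of diameter greater than $\ell$ is connected to such a point inside $B(y,3\ell)$. This proves (R2).
\end{proof}

To prove \eqref{eq:campbell}, couple the processes on the tori of sizes $n'\ge n$ with one process in $\R^k$, so that they agree in $B(0,n'/2)$. The failure probabilities in Lemma~\ref{lem:regular} have a negligible sum over $n'\ge n$. If all these graphs are regular, a vertex in $B(0,n/4)$ that lies in $\cC$ for the size $n'$ also does so for the size $n'+1$. Its component in $\R^k$ is then infinite. The converse is clear from (R2). Hence $\bar d>0$, and \eqref{eq:campbell} follows from Campbell's formula, translation invariance and Lemma~\ref{lem:basic}(a).

\begin{proof}[Proof of Lemma~\ref{lem:basic}]
(a) Except with probability $e^{-\ell}$, the walk makes at most $8t+\ell$ jumps. By the Carne--Varopoulos bound \cite{Ca}, the probability of being at $y'$ after $j$ jumps from $y$ is at most
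\[
2\sqrt{\deg(y')/\deg(y)}\,e^{-D^2/(2j)},
\]
where $D\ge|y-y'|/\ell$ is the graph distance. Sum over $j$ and $y'$.

(c) By (R1) and (R2), two vertices of $\cC\cap B(z,10\ell)$ are joined by a path with $O(\ell^{k+1})$ edges in $B(z,C\ell)$. Apply the Cauchy--Schwarz inequality and sum over $z$.

(b) Associate with each lattice point a vertex of $\cC$ within distance $\ell$. The Poincar\'e inequality on lattice cubes, together with (c), gives
\begin{equation}\label{eq:poincare}
\|u-A_ru\|_2^2\prec r^2\cE(u),\qquad\|A_ru\|_2^2\prec r^{-k}\|u\|_1^2\qquad\text{for }r\ge\ell^2.
\end{equation}
So $\phi(t)=\|q_t(y,\cdot)\|_2^2$ satisfies $\phi\le-Kr^2\phi'+Kr^{-k}$, with $K$ a power of $\ell$. Hence $\phi(t)\le Kr^{-k}+e^{-t/(Kr^2)}$. Taking $r^2=t/(K\ell)$ proves the bound on $q_t$, which is trivial when $t\le K\ell^5$. Spectral calculus then gives $\partial_tq_t\prec(1+t)^{-1-k/2}$. By (a), this kernel is negligible at distances greater than $\ell^4\sqrt{1+t}$. Summing it gives the second bound.

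(d) Since $A_r$ is self-adjoint, we must bound $\|(I-A_r)q_t(y,\cdot)\|_1$. By (a), the Cauchy--Schwarz inequality and \eqref{eq:poincare}, this is $\Op\big(t^{k/4}r\,\cE(q_t(y,\cdot))^{1/2}\big)$. Finally, $\cE(q_t(y,\cdot))\prec t^{-1-k/2}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:chart}]
The coordinates $\xi$ are obtained from normal coordinates by replacing $\xi_1$ with $\int_0^{\xi_1}\sqrt{\det\tilde g}\,d\xi_1$. Let $x(y)\in M$ be the point with microscopic coordinates $y$, and let $\mathcal R=\ell^5\sqrt T$. For $|y|\le2\mathcal R$ and $|y-y'|\le2\ell$, set
\[
\sd(y,y')=\epsilon^{-1}\rho(x(y))^{1/k}\,|x(y)-x(y')|_{\R^d}.
\]
In all other cases set $\sd(y,y')=|y-y'|$. This is a gauge with $\vartheta=C(\epsilon^2\mathcal R^2+\epsilon\ell)$. The prefactor depends only on $y$, so it does not affect the ranking of the neighbors of $y$. W.o.p.\ every point of $M$ has more than $m$ sample points within microscopic distance $\ell/4$. Since $M$ is embedded, $G_n$ and $G^\sd$ then agree in $B(0,\frac32\mathcal R)$, once we couple the two point processes in $B(0,3\mathcal R)$.

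By (R1) and (R2), a vertex in $B(0,\mathcal R)$ belongs to $\cC$ exactly when its component in $G_n$ has more than $\ell^{k+1}$ vertices. All these vertices are connected to each other in $G_n$. The charts centered at the net points overlap and $M$ is connected. So $G_n$ has only one component of this size, namely $V_n$.
\end{proof}

\subsection{Concentration inequalities}

Let $F$ be a bounded function of finitely many independent variables, and let $F^{(z)}$ be obtained by replacing the variable with index $z$ by an independent copy. By \cite[Theorem~2]{BBLM} and Jensen's inequality, for $p\ge2$,
\begin{equation}\label{eq:bblm}
\|F-\E F\|_{L^p}\le C\sqrt p\,\Big\|\Big(\sum_z(F-F^{(z)})^2\Big)^{1/2}\Big\|_{L^p}.
\end{equation}

\begin{lemma}\label{lem:local}
The following hold.
\begin{enumerate}[(i)]
\item Let $\varrho\ge\ell$. Suppose that $\Xi(y,\Pi)$ is bounded by $\ell^{k+1}$, depends only on $y$ and $\Pi\cap B(y,\varrho)$, and vanishes unless $y$ lies in one of $N$ given grid cubes of side $\varrho$. Then $\sum_{y\in\Pi}\Xi(y,\Pi)$ differs from its mean by $\Op(\varrho^k\sqrt N)$.
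\item W.o.p.\ the flat graph and $G^\sd$ agree away from a set $D$ such that $\#(D\cap B)\prec1+\vartheta\varrho^k$ for every ball $B$ of radius $\varrho\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Split the cubes into $C(k)$ classes, within each of which the contributions are independent. Each contribution is $\Op(\varrho^k)$, and truncating it at this size changes its mean negligibly. Apply Hoeffding's inequality.

(ii) Put $z$ in $D$ if the unit cell at $z$ contains a point $y\in\Pi$ whose distances to two other points of $\Pi\cap B(y,\ell)$ differ by at most $2\vartheta\ell$. If both graphs are regular, the points of all other cells choose the same neighbors in both. As in the proof of Lemma~\ref{lem:conc}, the graphs then agree away from $D$. By the Mecke formula, $\PP(z\in D)\le C\vartheta\ell^{2k}$. These events have range of dependence $3\ell$. Split the lattice into $O(\ell^k)$ classes of independent sites and apply Chernoff's bound.
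\end{proof}

Part (i) applies to the sums in Steps 4 and 5 of the proof of Theorem~\ref{thm:cons}. Indeed, on a regular flat graph, $\deg(y)\one_\cC(y)$ is determined by the points within distance $5\ell$ of $y$, and $\phi(y)$ by those within distance $2\ell^3\sqrt s$. These quantities therefore coincide w.o.p.\ with bounded local functions that are equivariant under translations and point reflections.

\end{document}
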